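\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cX}{{\cal X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\U}{{\rm U}}
\newcommand{\Unip}{{\rm Unip}}
\newcommand{\vV}{v^{\rm V}}
\newcommand{\vH}{v^{\rm H}}

\title{{\sf Unitary representations of $\Sp(2n,\R)$ with integral infinitesimal character}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
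\maketitle

\begin{abstract}
We determine the irreducible unitary representations of $\Sp(2n,\R)$ with integral infinitesimal character, regular or singular. They are exactly the members of Arthur packets. Equivalently, they are the summands of modules cohomologically induced, in the weakly fair range, from unitary characters and special unipotent representations.
\end{abstract}

\section*{\S\,\,0.\quad Introduction}

A Zuckerman functor turns a scalar generalized Verma module into a derived functor module $A_{\mathfrak q}(\lambda)$, and this module is unitary in the weakly fair range (\cite{V1}). Matumoto \cite{M3} controls scalar generalized Verma modules at very singular parameters by the translation principle of Vogan, Kobayashi and Trapa. That principle was developed for the study of singular unitary representations (\cite{K}, \cite{T}). This article deals with the question behind it: does weakly fair induction produce {\it all} unitary representations with integral infinitesimal character?

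For regular infinitesimal character, the answer is yes by a theorem of Salamanca-Riba \cite{S}. For $\U(p,q)$, Vogan conjectured that regularity can be dropped (\cite{T}). For symplectic groups, one must also induce from special unipotent representations. These were classified by Barbasch, Ma, Sun and Zhu (\cite{BMSZ1}, \cite{BMSZ2}). M{\oe}glin and Renard (\cite{MR1}, \cite{MR2}) showed that the resulting modules make up the Arthur packets.

Exhaustion at singular infinitesimal character is harder. Barbasch \cite{Ba} settled the spherical case. The algorithm of \cite{ALTV} tests any given representation, and the FPP theorem (\cite{W}, \cite{DM}) bounds the infinitesimal characters to be tested. For the split $p$-adic groups $\Sp_{2n}$ and ${\rm SO}_{2n+1}$, Atobe and M\'inguez \cite{AM} proved that unitary representations of good parity are of Arthur type, as conjectured by Tadi\'c and in \cite{HJLLZ}. They asked whether the same holds for real groups. We answer this for $\Sp(2n,\R)$.

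\medskip
{\bf Theorem} (Theorem 2.1.1) \quad
{\it An irreducible representation of $\Sp(2n,\R)$ with integral infinitesimal character is unitary if and only if it belongs to an Arthur packet. This happens if and only if it is a summand of a module cohomologically induced, in the weakly fair range, from unitary characters and a special unipotent representation of a Levi subgroup $\U(p_1,q_1)\times\cdots\times\U(p_k,q_k)\times\Sp(2n_0,\R)$.}
\medskip

In the proof we invert the Speh representations in the Grothendieck group. The result is a space of functions on configurations of a six-vertex model, built on the McKay graph of the real Weil group. Unitarity bounds the order of the pole along each Speh representation, and these bounds produce an Arthur parameter. We then show that the functions obeying the bounds are spanned by derived functor modules.

Testing unitarity by induction with Speh representations is the idea of \cite{AM}. The use of unique factorization and of ends of complementary series goes back to Tadi\'c \cite{Ta}. Our ``moves'' are real counterparts of the union-intersection operation on $p$-adic packets (\cite{At}), and the argument with height functions is modelled on \cite{Th}.

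Like \cite{AM} and \cite{MR1}, we quote Arthur's local theorems (\cite{A}, completed in \cite{AGIKMS}). Their proofs rest on the stabilization of the twisted trace formula, hence on the twisted weighted fundamental lemma. Our theorem inherits this dependence.

\setcounter{section}{1}\setcounter{subsection}{0}
\section*{\S\,\,1.\quad Notations and Preliminaries}

\subsection{General notations}

Put $G_n=\Sp(2n,\R)$ for $n\geqslant0$. A representation means a Harish-Chandra module of finite length. Normalized parabolic induction is written $\tau\times\tau'$ for general linear groups, and $\tau\rtimes\pi$ for $\GL(k,\R)\times G_n\subset G_{n+k}$.

For $\lambda\in\Z^n$, let $\cK_\lambda$ be the complexified Grothendieck group of representations of $G_n$ with infinitesimal character $\lambda$. It is finite-dimensional. Let $\cK$ be the direct sum of these spaces over all $n$ and all Weyl group orbits of $\lambda$.

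Consider the essentially square integrable representations of $\GL(1,\R)$ and $\GL(2,\R)$ whose infinitesimal characters have integer coordinates, and identify each with its contragredient. Let $\cR$ be the polynomial $\C$-algebra on this set. Expansion into standard modules gives each representation of $\GL(k,\R)$ with infinitesimal character in $\Z^k$ a class in $\cR$. The operation $\rtimes$ makes $\cK$ an $\cR$-module.

\subsection{Notations on parameters}

Let $I_r$ be the representation of the Weil group $W_\R$ induced from the character $(z/\bar z)^{r/2}$ of $\C^\times$. Put $\Gamma=\{1,\sgn,I_1,I_2,\dots\}$, $r(1)=r(\sgn)=0$ and $r(I_r)=r$. We write $\rho'\sim\rho$ if $\rho'$ occurs in $\rho\otimes I_1$. Thus $1\sim I_1$, $\sgn\sim I_1$ and $I_r\sim I_{r+1}$.

Let $S_c$ be the $c$-dimensional irreducible representation of ${\rm SL}(2,\C)$. We identify $(\rho,c)\in\Gamma\times\Z_{\geqslant1}$ with $\rho\otimes S_c$, and call $r(\rho)$ its {\it column} and $c$ its {\it level}. It is a {\it site} if $r(\rho)+c$ is odd, and a {\it face} otherwise. Sites of column $0$ are called {\it unipotent}. For a face $v=(\rho,c)$, put
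$$\vV=(\rho,c+1)+(\rho,c-1),\qquad \vH=\sum_{\rho'\sim\rho}(\rho',c).$$
Terms of level $0$ are omitted from sums and products. The faces {\it at} a site $(\rho,c)$ are its {\it upper} face $(\rho,c+1)$, its {\it lower} face $(\rho,c-1)$ if $c>1$, and its {\it lateral} faces $(\rho',c)$, $\rho'\sim\rho$.

A {\it virtual parameter} is a finite sum $m=\sum m_XX$ of sites, with $m_X\in\Z$, which has odd dimension and trivial determinant. Those with $m\geqslant0$ are the Arthur parameters of the groups $G_n$ with integral infinitesimal character.

A {\it spin} is a function $\eps$ from a set of sites to $\{\pm1\}$. We put $\eps(m)=\prod\eps(X)^{m_X}$. Two kinds of spins play a special role:
$$z(X)=(-1)^{\dim X},\qquad
\alpha_{(\rho,c)}(\rho',c')=\begin{cases}(-1)^{\min(c,c')}&\rho'=\rho,\\1&\rho'\neq\rho.\end{cases}$$
Here $(\rho,c)$ is a face. Finally, put
$$w(m)=\sum m_{(\rho,c)}\,\frac{c^3-c}{12}\dim\rho .$$
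For $v=(\rho,c)$ we have $w(\vV)-w(\vH)=\frac c2\dim\rho>0$.

\subsection{Speh representations}

Let $u(\rho,c)$ be the unitary representation of $\GL(c\dim\rho,\R)$ with Arthur parameter $\rho\otimes S_c$. We recall two facts.
\begin{itemize}
\item[(S1)] Any product of the $u(\rho,c)$ is irreducible, and each $u(\rho,c)$ is a prime element of the Grothendieck ring of the groups $\GL(k,\R)$ (\cite{V2}, \cite{Ta}).
\item[(S2)] In this ring we have (\cite{BR} \S10)
$$u(\rho,c)|\det|^{\frac12}\times u(\rho,c)|\det|^{-\frac12}
=u(\rho,c+1)\times u(\rho,c-1)+\prod_{\rho'\sim\rho}u(\rho',c).$$
\end{itemize}
Put $u_X=u(X)$ for a site $X$, and $o_v=u(v)|\det|^{1/2}$ for a face $v$. Write $u^m=\prod u_X^{m_X}$. In $\cR$, (S2) gives
\begin{equation}\label{square}
o_v^2=u^{\vV}+u^{\vH}.
\end{equation}

\begin{lem}\label{irr}
The representation $u_X\times o_v$ is irreducible.
\end{lem}
\begin{proof}
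By (S1) and (S2), $u_X\times o_v\times o_v^\vee$ has length two, and its constituents are products of unitary Speh representations. If $u_X\times o_v$ were reducible, each of them would be divisible by the prime $o_v^\vee$. This contradicts unique factorization, since $o_v^\vee$ is not unitary.
\end{proof}

For a site $X=(\rho,c)$, put
$$b_X^\pm=o_{(\rho,c+1)}o_{(\rho,c-1)}\pm\prod_{\rho'\sim\rho}o_{(\rho',c)}.$$
Let $\C[u,o]\subset\cR$ be the subalgebra generated by all $u_X$ and $o_v$.

\begin{lem}\label{laurent}
Let $\tau\in\cR$.

{\rm(1)} There is a monomial $u^m$ such that $u^m\tau\in\C[u,o]$.

{\rm(2)} For each site $X$, there are $k\geqslant0$ and a monomial $M$ in the $o_v$ and the $u_Y$ $(Y\neq X)$ such that $M(b_X^-)^k\tau\in\C[u,o]$.
\end{lem}
\begin{proof}
The twists of (S2) by powers of $|\det|$ form the $T$-system of the pair of graphs $(\Gamma,A_\infty)$. That is, the elements $u(\rho,c)|\det|^{t/2}$ with $r(\rho)+c+t$ odd arise from the cluster $\{u_X,o_v\}$ by alternately mutating the square product quiver at all sites and at all faces (cf.\ \cite{Ke}). Each of them needs only finitely many mutations, and they include the generators of $\cR$.

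Regard $u_X,o_v$ as indeterminates for a moment. By the Laurent phenomenon \cite{FZ}, each of these elements is a Laurent polynomial in the initial cluster, and also in each adjacent cluster. So the coefficient of $x^{-k}$, for an initial variable $x$ and $k>0$, is divisible by the $k$-th power of the exchange binomial of $x$.

The binomials $u^{\vV}+u^{\vH}$ are pairwise coprime. Hence our element is a polynomial in the $u_X^{\pm1}$, $o_v$ and $o_v^\vee$, which gives (1). It is also a polynomial in $u_X$, $b_X^+/u_X$, and the remaining variables and their inverses. By (\ref{square}), $b_X^+b_X^-\in u_X\C[u,o]$. This gives (2).
\end{proof}

\subsection{Arthur packets}

Let $\psi\geqslant0$ be a parameter. Its component group $\cS_\psi$ is the group of subsets of the support of $\psi$ of even total dimension. Its characters are the spins on the support, modulo $z$. Exactly one of $\eps$ and $\eps z$ satisfies $\eps(\psi)=1$, and we call it {\it normalized} for $\psi$.

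Arthur attaches to $(\psi,\eps)$ a unitary representation $\pi(\psi,\eps)$, possibly zero or reducible. The packet of $\psi$ consists of the constituents of these representations. We use the following results of \cite{A} (Theorems 2.2.1 and 2.4.1, Proposition 2.4.3, and Proposition 7.4.1 with its proof).
\begin{itemize}
\item[(A1)] For $s\in\cS_\psi$, let $\psi''$ be the sum of the sites in $s$, and put $\psi'=\psi-\psi''$. Let $s_\psi\in\cS_\psi$ be the image of $-1\in{\rm SL}(2,\C)$. Then
$$\Theta_{\psi,s}=\sum_\eps\eps(s_\psi s)\,\pi(\psi,\eps)$$
is the endoscopic lift of the stable character with parameter $(\psi'\otimes\det\psi',\psi'')$. The stable character $\Theta_{\psi,1}$ is determined by its twisted lift to the general linear group, which is the twisted character of $u^\psi$.
\item[(A2)] $u_X\rtimes\pi(\psi,\eps)$ is the sum of the $\pi(\psi+2X,\eps')$ over the extensions $\eps'$ of $\eps$.
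\item[(A3)] Let $\phi_\psi$ be the Langlands parameter of $\psi$. The sum of the squares of its real exponents is $w(\psi)$. If $\eps$ factors through $\cS_{\phi_\psi}$, the corresponding member of the $L$-packet of $\phi_\psi$ occurs once in $\pi(\psi,\eps)$. For all other constituents, the sum of squares is smaller. For tempered $\psi$, the $\pi(\psi,\eps)$ are the distinct members of the $L$-packet.
\end{itemize}
Note that $\eps$ factors through $\cS_{\phi_\psi}$ exactly when $\eps(\rho,c)$ is $1$ for even $c$ and is independent of $c$ for odd $c$.

Let
$$J_X(s,\pi):u_X|\det|^s\rtimes\pi\longrightarrow u_X|\det|^{-s}\rtimes\pi$$
be the standard intertwining operator, with Weyl group representatives as in \cite{A}. We say that $\pi$ is {\it $X$-scalar with leading term $\kappa s^d$} if $s^{-d}J_X(s,\pi)$ tends to the nonzero scalar $\kappa$ as $s\to0$. Put
$$N(s,X\otimes\psi)=\frac{L(s,\phi_X\otimes\phi_\psi)}{\epsilon(s,\phi_X\otimes\phi_\psi)\,L(1+s,\phi_X\otimes\phi_\psi)}.$$
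\begin{itemize}
\item[(A4)] Let $X$ occur in $\psi$, and let $\eps$ be normalized. If $\pi(\psi,\eps)\neq0$, it is $X$-scalar, with the leading term of $\eps(X)N(s,X\otimes\psi)C(s)$. Here $C$ is a nonzero meromorphic function which depends only on $X$ and $n$.
\end{itemize}
This is the local intertwining relation. That relation is an identity of traces, summed over the packet. After Fourier inversion on $\cS_\psi=\cS_{\psi+2X}$, it says that the normalized operator on $u_X\rtimes\pi(\psi,\eps)$ has the same trace as the scalar $\eps(X)$. The operator is unitary, so it equals this scalar.

\begin{lem}\label{free}
$\cK$ is a projective $\cR$-module, generated by tempered representations.
\end{lem}
\begin{proof}
Let $\cK_{\rm temp}$ be the span of the tempered representations. The basis of standard modules identifies $\cK$ with the tensor product of $\cK_{\rm temp}$ and the polynomial ring in the non-unitary generators of $\cR$. The other generators are the $u_X$ of level $1$. For such $X$, let $M_X$ have the basis $e_0$, $e_{k,\pm}$ $(k\geqslant1)$, with
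$$u_Xe_0=e_{2,+}+e_{2,-},\qquad u_Xe_{k,\pm}=e_{k+2,\pm}.$$
This is a free $\C[u_X]$-module. By (A2) and (A3), $\cK_{\rm temp}$ is the direct summand of the restricted tensor product $\bigotimes M_X$ given by odd dimension, trivial determinant and $z$-invariance.
\end{proof}

\subsection{Derived functor modules}

Let $X=(I_r,c)$ be a site. Its {\it segment} is $\{\frac{r-c+1}2,\dots,\frac{r+c-1}2\}\subset\Z$. For $p+q=c$ and $t=p-q$, let $\omega_{X,t}:\cK\to\cK$ be the Euler characteristic of cohomological induction from $\U(p,q)\times G_n$ to $G_{n+c}$. On $\U(p,q)$ we take the unitary character which adds this segment to the infinitesimal character, and the middle degree is counted positively. For other $t$, put $\omega_{X,t}=0$. Finally, put $P_{X,t}=\omega_{X,-t}\,\omega_{X,t}$.

On virtual characters, real and cohomological induction may be performed in either order (\cite{KV} Chapter XI, \cite{M2}). Together with induction in stages and the results of \cite{M1} and \cite{T} \S\S7, 9 on $\U(p,q)$, this gives the following.
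\begin{itemize}
\item[(D1)] $\omega_{X,t}$ commutes with $\tau\rtimes{}$ if $\tau\otimes\sgn(\det)\cong\tau$.
\item[(D2)] $\sum_tP_{X,t}=u_X$.
\item[(D3)] Suppose that the segment of $X=(I_r,c)$ is contained in that of $Y=(I_{r'},c')$. Then
$$\omega_{Y,t'}\,\omega_{X,t}=\omega_{X,-t}\,\omega_{Y,t'+2t},$$
and both sides vanish unless $|t+t'|\leqslant c'-c$.
\end{itemize}
In particular $(\sum_t\omega_{X,t})^2=u_X$, so $\sum_t\omega_{X,t}$ is injective.

Write a parameter as $\psi=\psi_u+X_1+\cdots+X_k$, where $\psi_u$ is unipotent and $X_i=(I_{r_i},c_i)$ with $1\leqslant r_1\leqslant\cdots\leqslant r_k$. Put $\psi_0=\psi_u\otimes\det\psi_u$. The theorem of M{\oe}glin and Renard (\cite{MR1}, \cite{MR2}) reads as follows.
\begin{itemize}
\item[(D4)] For $\pi_0$ in the packet of $\psi_0$, the class $\omega_{X_k,t_k}\cdots\omega_{X_1,t_1}\pi_0$ is that of a unitary representation, possibly zero. Moreover, $\pi(\psi,\eps)$ is the sum of the $\omega_{X_k,t_k}\cdots\omega_{X_1,t_1}\pi(\psi_0,\eps_0)$ over all $(t_i)$ satisfying
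$$\eps(X_i)=\delta^{c_i}(-1)^{\frac{c_i-t_i}2+c_i(c_1+\cdots+c_{i-1})+\frac{c_i(c_i-1)}2}\qquad(1\leqslant i\leqslant k).$$
Here $\delta$ is a sign, and $\eps_0$ is the restriction of $\eps$ to $\psi_u$, transported to $\psi_0$ and multiplied by a fixed spin. The sign and the fixed spin depend only on $\psi$ and the Whittaker data.
\end{itemize}

\subsection{Special unipotent representations}

Let ${\bf d}$ be a partition of $2n+1$ into odd parts, and let $\lambda_{\bf d}$ be the infinitesimal character of $\bigoplus S_{d_i}$. An irreducible representation is {\it special unipotent} for ${\bf d}$ if its annihilator is the maximal ideal with infinitesimal character $\lambda_{\bf d}$. Let $\Unip({\bf d})\subset\cK$ be the span of these representations.
\begin{itemize}
\item[(U1)] They are exactly the members of the packets of the unipotent parameters whose restriction to ${\rm SL}(2,\C)$ is $\bigoplus S_{d_i}$ (\cite{ABV} Chapter 27, \cite{AAM}).
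\end{itemize}

Let $F$ be the vector space with basis $e_a$ $(a\in\Z)$. Let $F^+$ and $F^-$ be the subspaces with ordered bases $e_a+e_{-a}$ $(a\geqslant0)$ and $e_a-e_{-a}$ $(a\geqslant1)$. Let ${\rm Coh}_n$ be the space of coherent families for $G_n$ on $\Z^n$. Evaluation at $\lambda$ identifies $\cK_\lambda$ with the coinvariants of ${\rm Coh}_n$ under the stabilizer of $\lambda$. Therefore
$$\cK=\bigoplus_n{\rm Coh}_n\otimes_{W(C_n)}F^{\otimes n},$$
and $\mathfrak{gl}(F^+)\oplus\mathfrak{gl}(F^-)$ acts on $\cK$. The highest weights are pairs of Young diagrams, which correspond to the representations of $W(C_n)$ by Schur-Weyl duality.

Label the parts of ${\bf d}$ by signs. A labelling is {\it balanced} if the sum of all signs is $-1$ and, for every $d$, the sum of the signs of the parts $\geqslant d$ lies in $\{0,\pm1\}$. It defines a pair of diagrams. A part $2k+1$ gives a column of length $k+1$ in the first diagram if its sign is $+$, and a column of length $k$ in the second if its sign is $-$. These pairs form the Lusztig left cell of $\lambda_{\bf d}$. In the corresponding irreducible modules, the part with infinitesimal character $\lambda_{\bf d}$ is the highest weight line. So the description of special unipotent characters by this cell (\cite{BV}, \cite{BMSZ1}) takes the following form.
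\begin{itemize}
\item[(U2)] $\Unip({\bf d})$ is spanned by the highest weight vectors of $\cK$ whose weights come from balanced labellings of ${\bf d}$.
\end{itemize}

\begin{lem}\label{divide}
Let $X_1,\dots,X_l$ be distinct unipotent sites. Let ${\bf d}'$ be obtained from ${\bf d}$ by adding, for each $i$, two parts equal to the level of $X_i$. If $y\in\Unip({\bf d}')$ lies in $u_{X_i}\cK$ for every $i$, then $y\in u_{X_1}\cdots u_{X_l}\Unip({\bf d})$.
\end{lem}
\begin{proof}
Parabolic induction takes coherent families to coherent families. So $\mathfrak{gl}(F^+)\oplus\mathfrak{gl}(F^-)$ acts by derivations on $\cR\subset{\rm End}(\cK)$. Let $X$ be unipotent of level $2k+1$. The character $u_X$ is the value at $e_k\wedge\cdots\wedge e_{-k}$ of a coherent family of finite-dimensional representations. Hence it is a highest weight vector, of weight $(1^{k+1};1^k)$.

Its factors in $\cR$ are again highest weight vectors. A proper factorization would therefore have a factor of weight $(\emptyset;1^k)$ with $k\geqslant1$. This weight belongs to the sign representation of $W(C_k)$. Applying the factor to the trivial representation of $G_0$, we would get a nonzero multiple of the trivial representation of $G_k$. But properly induced characters vanish on the regular elliptic set. So the $u_{X_i}$ are distinct primes, and Lemma \ref{free} shows that $y$ is divisible by their product.

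It remains to treat the case $l=1$. Write $y=u_Xy_0$. Multiplication by $u_X$ is injective, so the weight components of $y_0$ are highest weight vectors. Adding $(1^{k+1};1^k)$ to the weight of one of them gives the weight of a balanced labelling of ${\bf d}'$. This labelling has a part $2k+1$ of each sign. (For $k=0$, the sign $-$ occurs because the total is $-1$ and the larger parts contribute at least $-1$.) Removing these two parts leaves a balanced labelling of ${\bf d}$. Now apply (U2).
\end{proof}

\setcounter{section}{2}\setcounter{subsection}{0}
\section*{\S\,\,2.\quad Formulation of the main result}

\subsection{The main result}

\begin{thm}\label{main}
For an irreducible representation $\pi$ of $\Sp(2n,\R)$ with integral infinitesimal character, the following are equivalent.

{\rm(a)} $\pi$ is unitary.

{\rm(b)} $\pi$ belongs to an Arthur packet.

{\rm(c)} $\pi$ is a summand of some $\omega_{X_k,t_k}\cdots\omega_{X_1,t_1}\pi_0$ $(k\geqslant0)$, where $\pi_0$ is special unipotent and the columns of the sites $X_i$ satisfy $1\leqslant r_1\leqslant\cdots\leqslant r_k$.
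\end{thm}

By (D4) and (U1), (b) and (c) are equivalent and imply (a). Our task is to deduce (b) from (a).

\subsection{Configurations}

Let $m$ be a virtual parameter, and let $\eps$ be a spin on all sites. For a face $v$, put
$$V_v=\eps(\vV),\qquad H_v=\alpha_v(m)\,\eps(\vH).$$
We call $(m,\eps)$ a {\it configuration} if no face has $V_v=H_v=-1$. A face is then of {\it type V} if $V_v=-1$, of {\it type H} if $H_v=-1$, and {\it neutral} otherwise. A site $X$ is {\it obstructed} by its upper and lower faces of type H, and by its lateral faces of type V. Changing the sign of $\eps(X)$ gives a configuration exactly when no face obstructs $X$.

\begin{lem}\label{parity}
{\rm(1)} Replacing $(m,\eps)$ by $(m+\vV,\eps)$ changes $H_v$. Replacing it by $(m+\vH,\eps\alpha_v)$ changes $V_v$. In each case all other signs $V_{v'},H_{v'}$ stay the same.

{\rm(2)} In a configuration, the number of faces obstructing $X$ has the parity of $m_X$.
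\end{lem}
\begin{proof}
We have $\alpha_v(v'^{\rm V})=-1$ exactly when $v'=v$. Also $\alpha_v(v'^{\rm H})=\alpha_{v'}(\vH)$. This gives (1). For $X=(\rho,c)$, the spin $\alpha_{(\rho,c+1)}\alpha_{(\rho,c-1)}$ is $-1$ at $X$ and $1$ elsewhere. Hence
$$H_{(\rho,c+1)}H_{(\rho,c-1)}\prod_{\rho'\sim\rho}V_{(\rho',c)}=(-1)^{m_X},$$
which is (2).
\end{proof}

If $v$ is of type V in $(m,\eps)$, it is of type H in $(m-\vV+\vH,\eps\alpha_v)$. The passage between these two configurations is the {\it move} at $v$. Moves at different faces commute, and they preserve the virtual infinitesimal character of $m$.

Let $\Omega(m)$ be the profinite set of configurations $(m,\eps)$, with $\eps$ taken modulo $z$. Glue the sets $\Omega(m)$ by the moves, and call the resulting space $\cX$. The elements $\vV-\vH$ are linearly independent, so each $\Omega(m)$ is a compact open subset of $\cX$.

The {\it order} along $X$ is
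$$\ord_X(m,\eps)=\tfrac12\bigl(m_X+\hbox{the number of faces obstructing $X$}\bigr)\in\Z.$$
It is invariant under moves, so it is a locally constant function on $\cX$. Every point of $\cX$ has a representative in which nothing obstructs $X$. Changing $\eps(X)$ in it defines an involution $\iota_X$ of $\cX$, the {\it flip} at $X$. In that representative, the upper and lower faces switch between neutral and type V, and the lateral faces between neutral and type H.

A {\it window} is a set $W$ of sites of the form $\{r(\rho)+c\leqslant2N+1\}$. We also write $W$ for the sum of its sites. A face is {\it inside} $W$ if $r(\rho)+c\leqslant2N$. A {\it $W$-configuration} is a pair $(m,\eps)$, with $m$ supported on $W$ and $\eps$ a spin on $W$, such that no face inside $W$ has $V_v=H_v=-1$. It extends to a configuration in which no other face is of type V. Let $[m,\eps]$ be the characteristic function of the set of its extensions.

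\subsection{Reformulation in terms of configurations}

By Lemma \ref{free}, $\cK$ embeds in its localization $\cK[u^{-1}]$ at all the $u_X$. Let $C_c^\infty(\cX)$ be the space of locally constant functions with compact support.

\begin{prop}\label{model}
There is a linear isomorphism $\Phi:C_c^\infty(\cX)\to\cK[u^{-1}]$ such that
$$\Phi[m,\eps]=u^{-kW}\,\pi(m+2kW,\eps)$$
for every $W$-configuration and every $k$ for which $m+2kW$ is strictly positive on $W$.
\end{prop}

For $y\in\cK$, put $f_y=\Phi^{-1}(y)$. Let $\cL$ be the space of those $y\in\cK$ for which every $\ord_X$ is non-negative on the support of $f_y$. Let $\cA\subset\cK$ be the span of the irreducible representations which belong to Arthur packets.

\begin{thm}\label{reform}
Every irreducible unitary representation in $\cK$ lies in $\cL$, and $\cL=\cA$.
\end{thm}

Irreducible representations are linearly independent, so this implies Theorem \ref{main}.

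\setcounter{section}{3}\setcounter{subsection}{0}
\section*{\S\,\,3.\quad Proof of the main result}

\subsection{Intertwining operators}

A nonzero subquotient of an $X$-scalar representation is $X$-scalar with the same leading term. Hence $X$-scalar representations with different leading terms span independent subspaces of $\cK$.

\begin{lem}\label{scalar}
{\rm(1)} Let $\tau$ be one of the $u_Y$ or $o_v$. If $\pi$ is $X$-scalar, so is $\tau\rtimes\pi$. The ratio of their leading terms depends only on $X$, $\tau$ and $n$.

{\rm(2)} If $\pi$ is irreducible and unitary, then $u_X\rtimes\pi$ is a direct sum of $X$-scalar representations.
\end{lem}
\begin{proof}
Write $u_s=u_X|\det|^s$. Up to a constant, $J_X(s,\tau\rtimes\pi)$ is the composition
$$u_s\times\tau\rtimes\pi\to\tau\times u_s\rtimes\pi\to\tau\times u_{-s}\rtimes\pi\to u_{-s}\times\tau\rtimes\pi .$$
The middle map is induced from $J_X(s,\pi)$. By (S1) and Lemma \ref{irr}, $u_X\times\tau$ is irreducible. So the leading coefficients of the two outer maps are isomorphisms, and their composition is a scalar. This proves (1).

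In (2), $u_s\rtimes\pi$ is unitary for imaginary $s$, and irreducible for generic such $s$. So $J_X(s,\pi)^*J_X(s,\pi)$ is a scalar on the imaginary axis. The leading coefficient $R$ of $J_X(s,\pi)$ is therefore a nonzero multiple of a unitary operator.

Now take $\tau=u_X$ above. The outer maps have scalar leading coefficients, so the leading coefficient of $J_X(s,u_X\rtimes\pi)$ is a multiple of $1\rtimes R$. Hence each eigenspace of $R$ is $X$-scalar.
\end{proof}

\begin{lem}\label{gamma}
For a site $X$ and a face $v$, the ratio $N(s,X\otimes\vH)/N(s,X\otimes\vV)$ tends to $\alpha_v(X)$ as $s\to0$.
\end{lem}
\begin{proof}
For a self-dual parameter, $N(s)=\gamma(s)^{-1}L(1-s)/L(1+s)$. We have $\vH=v\otimes I_1$ and $\vV=v\otimes S_2$. The discrete series with parameter $I_1$ lies in $|\cdot|^{1/2}\times|\cdot|^{-1/2}$, so the two $\gamma$-factors agree. The limit is thus $(-1)^e$, where $e$ is the difference of the orders of the poles of the two $L$-factors at $s=1$.

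Decompose $X\otimes v$ into terms $\sigma\otimes S_d$ with $\sigma\in\Gamma$. Here $r(\sigma)+d$ is even. If $r\geqslant0$ and $r+d'$ is odd, the $L$-factor of $I_r\otimes S_{d'}$ has a pole of order $\max(0,\frac{d'-1-r}2)$ at $s=1$. So the terms with $\dim\sigma=2$ contribute nothing to $e$.

Let $\dim\sigma=1$. The order for $I_1\otimes S_d$ is $\frac d2-1$. The order for $\sigma\otimes(S_{d+1}\oplus S_{d-1})$ is $\frac d2$ if $\sigma=1$, and $\frac d2-1$ if $\sigma=\sgn$. So $e$ is the number of terms with $\sigma=1$. For $v=(\rho,c)$ and $X=(\rho',c')$, this number is $\min(c,c')$ if $\rho=\rho'$, and $0$ otherwise.
\end{proof}

\subsection{Proof of Proposition \ref{model}}

\begin{lem}\label{mult}
Let $v$ be a face, and let $\psi\geqslant0$ contain every site of $\vV+\vH$. For a spin $\eps$ on the support of $\psi$, put
$$A=\pi(\psi+\vV,\eps),\qquad B=\pi(\psi+\vH,\eps\alpha_v).$$
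If $V_v=H_v=-1$ for $(\psi,\eps)$, then $\pi(\psi,\eps)=0$ and $A=B$. Otherwise
$$o_v\,\pi(\psi,\eps)=\begin{cases}A&\hbox{if $v$ is of type H,}\\B&\hbox{if $v$ is of type V,}\\A+B&\hbox{if $v$ is neutral.}\end{cases}$$
\end{lem}
\begin{proof}
The parameters $\psi$, $\psi+\vV$ and $\psi+\vH$ have the same component group. Let $s$ belong to it, and let $\psi'$ be as in (A1). By (S1) and (S2), $o_v\times u^{\psi'}\times o_v^\vee$ has two constituents, $u^{\psi'+\vV}$ and $u^{\psi'+\vH}$. They are distinct and self-dual. So its twisted character is a sum of theirs, with signs. The same is true after twisting by $\det\psi'$. Ordinary and twisted lifting commute with parabolic induction, and so (A1) gives
$$o_v\,\Theta_{\psi,s}=a(s)\,\Theta_{\psi+\vV,s}+b(s)\,\Theta_{\psi+\vH,s},\qquad a(s),b(s)\in\{\pm1\}.$$
The standard module of $o_v$ carries the standard modules of $\phi_\psi$ to those of $\phi_{\psi+\vV}$, keeping the character of the component group. By (A3) it follows that $a(s)=1$, and that $o_v\rtimes\pi(\psi,1)$ shares a constituent with $\pi(\psi+\vV,1)$. Fourier inversion now gives
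\begin{equation}\label{fourier}
o_v\,\pi(\psi,\eps)=\pm\pi(\psi+\vV,\eps)+\sum_\xi\pm\hat b(\xi)\,\pi(\psi+\vH,\eps\xi).
\end{equation}

Every nonzero representation in (\ref{fourier}) is $X$-scalar for all $X$ in $\psi$. Divide its leading terms by those of $\pi(\psi+\vV,1)$, and call the resulting function of $X$ its {\it label}. By (A4) and Lemmas \ref{scalar} and \ref{gamma}, the labels are as follows, each spin being normalized for its own parameter:
$$o_v\,\pi(\psi,\eps):\ \eps,\qquad \pi(\psi+\vV,\eps'):\ \eps',\qquad \pi(\psi+\vH,\eps'):\ \eps'\alpha_v .$$
Terms with different labels are independent. Taking $\eps=\xi$ and using $\pi(\psi+\vH,1)\neq0$, we see that $\hat b(\xi)=0$ unless $\xi=\alpha_v$ modulo $z$. Since $b(s)=\pm1$, we get $\hat b(\alpha_v)=\pm1$. Thus
$$o_v\,\pi(\psi,\eps)=\pm A\pm B .$$

Normalize $\eps$ for $\psi$. The label of $A$ is $\eps$ if $V_v=1$, and $\eps z$ otherwise. The label of $B$ is $\eps$ if $H_v=1$, and $\eps z$ otherwise. We compare the terms with each label. Since $o_v$ acts injectively and all terms are true representations, this proves everything except the signs in the neutral case.

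In that case, $v$ is of type H for $A$ and of type V for $B$. So $o_vA=u^{\vV}\pi(\psi,\eps)$ and $o_vB=u^{\vH}\pi(\psi,\eps)$. By (\ref{square}), $o_v(A+B)=o_v^2\,\pi(\psi,\eps)$, and we cancel $o_v$.
\end{proof}

We can now prove Proposition \ref{model}. By (A2) and the vanishing in Lemma \ref{mult}, the formula for $\Phi$ is independent of $k$ and compatible with enlarging $W$. By the equality $A=B$, it is compatible with moves. So $\Phi$ is well defined. Its image contains the tempered representations and is stable under the $u_X^{\pm1}$ and the $o_v$. By Lemmas \ref{laurent} (1) and \ref{free}, $\Phi$ is surjective.

Any element of $C_c^\infty(\cX)$ is a combination of functions $[m,\eps]$ for a single window $W$. After moves, we may assume that no face inside $W$ is of type V. Then $\eps$ factors through the component group of $\phi_{m+2kW}$. By (A3), distinct such pairs $(m,\eps)$ have distinct leading constituents. So their images are linearly independent, and $\Phi$ is injective. \hfill Q.E.D.

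\subsection{A consequence of unitarity}

\begin{lem}\label{pole}
Let $y\in\cK$ and $l\leqslant0$. Suppose that $\ord_X\geqslant l$ on the support of $f_y$. Then the restriction of $f_y$ to $\{\ord_X=l\}$ is $\iota_X$-invariant.
\end{lem}
\begin{proof}
Let ${\cal F}^j$ be the space of functions in $C_c^\infty(\cX)$ supported on $\{\ord_X\geqslant j\}$. We identify ${\cal F}^j/{\cal F}^{j+1}$ with the functions on $\{\ord_X=j\}$. The $u_Y$ with $Y\neq X$, and the $o_v$ with $v$ not at $X$, preserve $\ord_X$. They act injectively on these quotients.

Represent each point so that nothing obstructs $X$, and let $v$ be a face at $X$. By Lemma \ref{mult}, $o_v$ preserves ${\cal F}^j$. On the quotient, it acts by the injective map
$$(m,\eps)\mapsto\begin{cases}(m+\vH,\eps\alpha_v)&\hbox{if $v$ is upper or lower,}\\(m+\vV,\eps)&\hbox{if $v$ is lateral.}\end{cases}$$
Write $X=(\rho,c)$ and $T=o_{(\rho,c+1)}o_{(\rho,c-1)}$. Then $T$ and $\prod o_{(\rho',c)}$ change $m$ in the same way. The first changes the spin at $X$ only, and the second changes no spin. So on the quotient we have $b_X^\pm=T(1\pm\iota_X)$. Since $T$ is injective and commutes with $b_X^\pm$, it commutes with $\iota_X$.

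If $\sigma$ is tempered, then $f_\sigma\in{\cal F}^0$, and its restriction to $\{\ord_X=0\}$ is $\iota_X$-invariant by (A2). Hence $b_X^-f_\sigma\in{\cal F}^1$. Lemmas \ref{laurent} (2) and \ref{free} now give $M(b_X^-)^kf_y\in{\cal F}^1$ for suitable $M$ and $k\geqslant1$. So $(1-\iota_X)^k=2^{k-1}(1-\iota_X)$ kills the class of $f_y$ in ${\cal F}^l/{\cal F}^{l+1}$.
\end{proof}

\begin{prop}\label{unitary}
Every irreducible unitary representation $\pi$ in $\cK$ lies in $\cL$.
\end{prop}
\begin{proof}
Fix $X$, and let $\Pi$ be an $X$-scalar summand of $u_X\rtimes\pi$. We claim that the support of $f_\Pi$ cannot contain both a point $x$ and $\iota_Xx$.

Suppose it does. Write $f_\Pi$ as a combination of functions $[m,\eps]$ with disjoint supports, for a large window $W$. We may arrange that the terms containing $x$ and $\iota_Xx$ have the same $m$, with $m_X$ even, and differ only in $\eps(X)$. For large $k$, this expresses $u^{kW}\rtimes\Pi$ through linearly independent $X$-scalar representations $\pi(m+2kW,\eps)$. By Lemma \ref{scalar}, $u^{kW}\rtimes\Pi$ is $X$-scalar, so all of them have the same leading term. But our two terms have opposite leading terms, by (A4). This proves the claim.

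By Lemma \ref{pole}, $\ord_X\geqslant1$ on the support of $f_\Pi$. By Lemma \ref{scalar} (2), the same holds for $u_X\rtimes\pi$. Multiplication by $u_X$ raises $\ord_X$ by one, so $\ord_X\geqslant0$ on the support of $f_\pi$.
\end{proof}

\subsection{Construction of an Arthur parameter}

\begin{prop}\label{parameter}
If $0\neq y\in\cL$, then the support of $f_y$ meets $\Omega(m)$ for some $m\geqslant0$.
\end{prop}
\begin{proof}
Let $S$ be the support. All orders are non-negative on $S$. By Lemma \ref{pole}, $S$ is stable under flips at sites of order $0$. Put
$$\wt(m,\eps)=w(m)-\sum_{(\rho,c)\ {\rm of\ type\ V}}\tfrac c2\dim\rho\ \in\ \tfrac12\Z\cup\{-\infty\}.$$
This is a function on $\cX$. It is bounded above on $S$ because $S$ is compact, and finite somewhere on $S$ because $S$ is open. Let $x\in S$ maximize it.

\medskip
{\it Step 1.} If $\ord_X(x)=0$, then the upper face of $X$ is neutral at $x$.

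Otherwise, flipping $X$ removes its upper face from the sum and adds at most its lower face. This increases $\wt$.

\medskip
{\it Step 2.} Let $X=(\rho,c)$ and $Y=(\rho',c+1)$, with $\rho'\sim\rho$, have order $0$ at a point of $S$ of finite weight. If the lower face $v'$ of $Y$ is neutral, then so is the upper face $v$ of $X$.

Suppose not. The only faces at both sites are $v$ and $v'$. Choose a representative in which nothing obstructs $X$ and only $v$ obstructs $Y$. Then $m_X=0$ and $m_Y=-1$. Flip $X$, so that $v$ becomes neutral and $v'$ of type H. Move at $v'$, so that $m_Y=0$ and nothing obstructs $Y$. Flip $Y$, and then move at $v$.

We are now in the initial situation again, but $w(m)$ has increased by a fixed positive amount. Only the faces at $X$ and $Y$ have changed type. Repeating this makes $\wt$ unbounded on $S$, which is absurd.

\medskip
{\it Step 3.} By descending induction on $c$, we construct configurations $x_c=(m,\eps)$ in $S$ with the following properties.
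\begin{itemize}
\item[(i)] $m_X\geqslant0$ for all sites of level $>c$.
\item[(ii)] No face of level $\leqslant c$ is of type V.
\item[(iii)] $x_c$ is obtained from $x_{c+1}$ by finitely many moves, and flips at sites of level $c+1$. In $x_c$, these sites have order $0$ and neutral lower faces.
\end{itemize}
For all large $c$, let $x_c$ be the representative of $x$ with no face of type V.

Given $x_c$ with $c\geqslant1$, let $X=(\rho,c)$ satisfy $m_X<0$. By (ii), only its upper and lower faces can obstruct it. Hence $\ord_X=0$.

We claim that its upper face is neutral. If some $(\rho',c+1)$ with $\rho'\sim\rho$ has been flipped, this follows from (iii) and Step 2. Otherwise $\ord_X$ has not changed since $x$, so the face was neutral at $x$ by Step 1. Since then, only a flip at $(\rho,c+2)$ can have touched it, and by (iii) it is neutral after such a flip.

Thus $m_X=-1$, and the lower face of $X$ exists and is of type H. Move at this face, which makes $m_X=0$, and then flip $X$. The lower face becomes neutral, and no face of level $\leqslant c$ is of type V. These operations do not affect the multiplicities or the obstructing faces of the other sites of level $c$. We perform them for all such $X$ and obtain $x_{c-1}$.

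The configuration $x_0$ has $m\geqslant0$.
\end{proof}

\subsection{Heights}

In 3.5--3.7 we fix $m\geqslant0$ and a window $W$ containing its support. A site $X$ is {\it free} if $m_X=0$, and {\it fixed} otherwise.

We draw configurations in the plane. A {\it point} is a pair $(r,c)$ of non-negative integers with $r+c$ odd, and its {\it neighbours} are the points $(r\pm1,c\pm1)$. For $r,c\geqslant1$, it is the site $(I_r,c)$. The point $E_c=(0,c)$ stands for both unipotent sites of level $c$, and its spin is the product of their spins. Points of level $0$ have spin $1$. We also write $O_c=(1,c)$ for the points of column $1$. A face of column $r\geqslant1$ is a {\it square}, with corners $(r,c\pm1)$ and $(r\pm1,c)$.

The columns $r$ and $r+1$ contain exactly one point of each level $c$ between them. Let $\eps_{r,c}$ be its spin, and put
$$n_r=\sum_{1\leqslant r'\leqslant r}\sum_cc\,m_{(I_{r'},c)}.$$
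There is a unique function $h_r$ with $h_r(0)=0$ and steps $\pm1$ such that
\begin{equation}\label{height}
\eps_{r,c}=(-1)^{\frac{c-h_r(c)}2+cn_r+\frac{c(c-1)}2}.
\end{equation}
Its steps are $h_r(i)-h_r(i-1)=(-1)^{i+1+n_r}\eps_{r,i}\,\eps_{r,i-1}$. The {\it height} of a point $(r,c)$ with $r\geqslant1$ is $h_{r-1}(c)$, and that of $E_c$ is $h_0(c)$.

Let $v=(I_r,c)$ be a square, and put $\sigma_v=(-1)^{\sum_{c'>c}m_{(I_r,c')}}$. Then $\sigma_v=\alpha_v(m)(-1)^{n_r-n_{r-1}}$, and therefore
\begin{equation}\label{step}
h_r(i)-h_r(i-1)=\sigma_vH_v\bigl(h_{r-1}(i)-h_{r-1}(i-1)\bigr)\qquad(i=c,\ c+1).
\end{equation}
For even $r$, the same formula holds for $i=1$, with $c=0$ and $H_v=1$. Also, $V_v=-1$ exactly when the steps for $i=c$ and $i=c+1$ are equal, and then $H_v=1$. Hence there is an isometry $g_v:t\mapsto\sigma_vt+{\rm const}$ of $\Z$ which carries $h_{r-1}(c\pm1)$ to $h_r(c\pm1)$.

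Use $g_v$ to compare $h_{r-1}$ with $h_r$. We obtain a {\it local height function} on the corners of $v$, well defined up to isometry. It changes by $\pm1$ along each edge. The square is of type V when its upper and lower corners have different local heights, and of type H when its other two corners do.

The isometries just above and below a free site coincide. Those at a fixed site determine each other through the height of that site. This has three consequences.
\begin{itemize}
\item The $g_v$ depend only on $m$ and the heights of the fixed sites.
\item A free site $Z$ of positive column and its neighbours carry a common local height function. A square obstructs $Z$ exactly when the two neighbours of $Z$ in it have different local heights.
\item If all neighbours of such a $Z$ have the same local height, changing $\eps(Z)$ reflects the local height of $Z$ in this value. It changes no other height.
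\end{itemize}

Next we look at column $0$. For $\gamma\in\{1,\sgn\}$ and even $c$, we have
$$H_{(\gamma,c)}=(-1)^{\sum_{c'<c}m_{(\gamma,c')}}\,\eps(O_c).$$
For $c=0$ we read this as $1$. Call $O_c$ a {\it leaf} if both signs $H_{(\gamma,c)}$ are $-1$, and a {\it centre} if both are $1$. Since $\dim m$ is odd, neither occurs above the highest fixed unipotent site.

The {\it state} of $E_c$ is the triple consisting of the two unipotent spins of level $c$ and the height of $E_c$. Let $(\gamma,c)$ be free. The condition $H_{(\gamma,c\pm1)}=1$ prescribes the same spin for $O_{c-1}$ and $O_{c+1}$. Given the state of $E_c$, it thus prescribes the same height for them. We call this height the {\it $\gamma$-mirror}. Let $s_\gamma$ be the involution of states which changes the spin of $(\gamma,c)$ and reflects the height in the $\gamma$-mirror.

The {\it orbit} of a state is its orbit under the $s_\gamma$ with $(\gamma,c)$ free. There are two cases.
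\begin{itemize}
\item[(O1)] Both sites are free and the two mirrors coincide. The orbit has four states and two heights, and each $s_\gamma$ exchanges the heights. Each of $O_{c\pm1}$ is a leaf or a centre.
\item[(O2)] Otherwise, the orbit is a point, a pair, or a line on which $s_1$ and $s_\sgn$ act alternately. The height determines the state within the orbit.
\end{itemize}

\begin{lem}\label{states}
The states of a $W$-configuration depend only on its unipotent spins. Suppose that the unipotent spins of two $W$-configurations differ at just one free site $(\gamma,c)$. Then their states at $E_c$ are exchanged by $s_\gamma$, and their other states agree.
\end{lem}
\begin{proof}
The heights of $E_{i-1}$ and $E_{i+1}$ differ exactly when one of the two signs $V_{(\gamma,i)}$ is $-1$ and the other is $1$. In that case the condition $H_{(\gamma,i)}=1$ at the face of type V determines $\eps(O_i)$, and hence the difference of heights. So we may compute the states with any spins of the $O_i$ that are allowed by the faces of column $0$.

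Let $(\gamma,c\pm1)$ be a face inside $W$. It is of type V in one of the two configurations. The spin of $O_{c\pm1}$ in that configuration has $H_{(\gamma,c\pm1)}=1$, and is allowed for both. So we may compute both families of states with the same spins in column $1$, the neighbours of $E_c$ lying on the $\gamma$-mirror. The assertion follows.
\end{proof}

\subsection{Classes of configurations}

Two configurations with parameter $m$ are {\it equivalent} if
\begin{itemize}
\item they have the same height at every fixed site of positive column, and
\item at every $E_c$ in $W$, their states lie in the same orbit.
\end{itemize}
A {\it class} is the image in $\Omega(m)$ of an equivalence class. It is compact and open.

\begin{prop}\label{class}
If $\cP$ is a class, then $\Phi(1_\cP)\in\cA$.
\end{prop}
\begin{proof}
{\it Step 1.} We apply (D4) to $\psi=m+2W$. In each column, we first apply the two additional copies of each site consecutively. Then we apply the sites of $m$ in decreasing order of level. By (D3), each additional pair acts by some $P_{X,t_X}$. We show that in a nonzero term with spin $\eps$, the number $\delta t_X$ is the height of $X$.

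If the segment of $X$ lies in that of $Y$, then (D3) gives
$$\omega_{Y,t'}P_{X,t}=P_{X,-t}\,\omega_{Y,t'},\qquad
\omega_{X,t}P_{Y,t'}=P_{Y,t'-2t}\,\omega_{X,t}.$$
In particular, $P_{X,t}$ and $P_{Y,t'}$ commute. Their product vanishes unless $|t-t'|$ is at most the difference of the levels. These rules apply to two sites in the same column, and to two neighbours.

Carry the factors $P_{X,t_X}$ of column $r$ past the other factors of that column, and let $t_X'$ be the new labels. Each factor passed changes both $\frac{c-t_X}2$ and $c(c_1+\cdots+c_{i-1})$ by $c$ modulo $2$, where $c$ is the level of $X$. The difference of the labels above and below a square $v$ is multiplied by $\sigma_v$ in total.

The $P$'s of column $r$ now stand next to those of column $r+1$. So $|t_X'-t_Y|=1$ for neighbours $X,Y$ in these two columns. Comparing (D4) with (\ref{height}), we see that $\delta t_X'$ and $\delta t_Y$ are the values of $h_r$, for every $r\geqslant1$. For column $1$, the rule for differences and (\ref{step}) then show that the $\delta t_X$ are the values of $h_0$. This proves our assertion.

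By (D3), a factor $\omega_{X,t}$ coming from $m$ has $t=(-1)^jt_X$, where $j$ is the number of earlier factors from $m$ in its column. So prescribing the labels of these factors is the same as prescribing the heights of the fixed sites of positive column.

\medskip
{\it Step 2.} Let $\omega$ be the product of the factors coming from $m$, with the labels prescribed by $\cP$. Let $\psi_0$ be attached to $\psi$ as in (D4). The operators $\sum_t\omega_{X,t}$ are injective. So each $\eps_0$ with $\pi(\psi_0,\eps_0)\neq0$ comes from a $W$-configuration, and has states by Lemma \ref{states}.

Let $y$ be the sum of the nonzero $\pi(\psi_0,\eps_0)$ for which the states of $\eps_0$ or $\eps_0z$ lie in the orbits that define $\cP$. By Lemma \ref{states}, a nonzero term which differs from a term of $y$ only at one free site is again a term of $y$. By (A2), $y$ is therefore divisible by $u_X$ for every unipotent site $X$ of $W$. By (U1) and Lemma \ref{divide},
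$$y=\Bigl(\prod_{X\in W\ {\rm unipotent}}u_X\Bigr)\,y_0,$$
where $y_0$ is a combination of special unipotent representations.

Expand $u^W\omega y_0$ by (D1) and (D2). By Step 1 and (D4), the result is the sum of the $\pi(\psi,\eps)$ over the $W$-configurations in $\cP$. Hence $\Phi(1_\cP)=\omega y_0$. This lies in $\cA$ by (U1) and (D4).
\end{proof}

\subsection{Connectedness of a class}

Let $0\neq y\in\cL\cap\cK_\lambda$, and put $f=f_y$. Every configuration in the support of $f$ has infinitesimal character $\lambda$. By Proposition \ref{parameter}, we can choose $m\geqslant0$ such that $f$ does not vanish on $\Omega(m)$. We choose such an $m$ with $w(m)$ {\it maximal}. We take $W$ so large that $f(\eps)=f(m,\eps)$ depends only on the spins in $W$.

Suppose that two $W$-configurations differ only at a free site $X$. Then $f$ takes the same value on them. Indeed, no face inside $W$ obstructs $X$. Extend one of them so that no face outside $W$ is of type V. At most the upper face can then obstruct $X$, and by Lemma \ref{parity} (2) it does not. So $\ord_X=0$, and Lemma \ref{pole} applies.

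A {\it string} is a maximal sequence $E_c,E_{c+2},\dots,E_{c'}$ in which all the intermediate points $O_i$ are leaves. It may consist of one point. It is finite, and all its members have the same pair of unipotent spins.

\begin{lem}\label{string}
Let $f(\eps)\neq0$. Consider a string whose sites are all free, and which is adjacent to a leaf or a centre. Changing all the unipotent spins of this string gives a configuration with the same value of $f$.
\end{lem}
\begin{proof}
The points of column $1$ just above and below the string are centres. For a site $Y=(I_r,c)$, put
$$\Delta(Y)=\{(\rho',c')\in\Gamma\times\Z\mid r(\rho')+c'\hbox{ even},\ r(\rho')+|c'-c|\leqslant r-1\}.$$
Call $Y$ an {\it apex} if all elements of $\Delta(Y)$ are faces of type H, and those of column $0$ belong to leaves of our string. There are finitely many apexes. Those of column $1$ are the leaves of the string.

\medskip
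{\it Step 1.} Every apex $Y$ is free.

Move at all squares of $\Delta(Y)$. At each level of its part in column $0$, also move at one of the two faces, taking $1$ and $\sgn$ alternately. Each move adds $\vV-\vH$ to $m$. The site $Y$ loses one. The other sites of positive column gain as much as they lose, and no unipotent site loses more than it gains. If $m_Y>0$, the new parameter is non-negative and has larger $w$. This contradicts the choice of $m$.

\medskip
{\it Step 2.} If the upper face of an apex $Y=(I_r,c)$ is of type H, then $(I_{r+1},c+1)$ is an apex. The same holds for the lower face and $(I_{r+1},c-1)$.

Consider in turn the sites of column $r-i$ and level $c+i$, for $i=1,\dots,r$. Each is an apex or belongs to the string, so it is free. Its lower face is of type H, and by induction so are its lateral faces. By Lemma \ref{parity} (2), its upper face is of type H. These upper faces complete the larger triangle. The downward case is the same, and there the parity also shows that the required lower faces exist.

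\medskip
{\it Step 3.} Flip all apexes, in decreasing order of column.

At the turn of $Y$, its lateral faces of smaller column are still of type H. If its upper or lower face was of type H, it has been made neutral by the flip of the apex from Step 2. Flips in the column of $Y$ cannot make these two faces of type H. So at most one face obstructs $Y$, and by parity none does. Each flip therefore takes place at order $0$ and preserves $f$.

After these flips, all neighbours of the string are centres. By parity, no face obstructs its sites, and we flip them one after another. This changes no sign $V_v$ or $H_v$, except at the faces of column $0$ just above and below the string. These are not faces at an apex. So we can undo the flips of the apexes in reverse order.
\end{proof}

\begin{prop}\label{constant}
If $f(\eps)\neq0$, then $f$ is constant on the class of $\eps$.
\end{prop}
\begin{proof}
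Let $\eps'$ be equivalent to $\eps$. We regard both as $W$-configurations, and transform $\eps$ into $\eps'$ without changing $f(\eps)$ or the equivalence class.

The isometries $g_v$ are the same for both. Write $h$ and $h'$ for the local height functions. Then $d=\frac12|h-h'|$ is a well-defined function on the points of $W$. It vanishes at the fixed sites of positive column, and at the points of level $0$, which we adjoin to $W$. Let $D$ be its maximum. We use induction on $\sum d$.

\medskip
{\it Step 1.} Suppose $D>0$. At a point $Z$ with $d(Z)=D$, orient the local heights so that $h(Z)>h'(Z)$. Write $Z\to Y$ if $Y$ is a neighbour of $Z$ in $W$ with $h(Y)=h(Z)+1$. Then $h(Y)-h'(Y)\geqslant2D$. So $d(Y)=D$, and the orientations at $Z$ and $Y$ agree. We note the following.
\begin{itemize}
\item[$(*)$] If $A\to B\to C$ are three corners of a square, and $B'$ is the fourth, then $A\to B'\to C$.
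\end{itemize}
There is no closed directed walk. Otherwise, $(*)$ at a point of highest level would give another one of the same length, with a smaller sum of levels. Hence every directed walk can be continued to a {\it sink}, that is, a point $Z$ with $d(Z)=D$ whose neighbours in $W$ all have local height $h(Z)-1$.

\medskip
{\it Step 2.} No square inside $W$ obstructs a sink $Z$.

If $Z$ has column $\geqslant2$, we flip it, and $\sum d$ decreases.

Let $Z=E_c$. Its orbit contains a state of smaller height. By (O1) and (O2), some $s_\gamma$ with $(\gamma,c)$ free lowers its height. Then the neighbours of $Z$ lie on the $\gamma$-mirror, so we can flip $(\gamma,c)$.

Let $Z=O_c$. Since $E_{c-1}$ and $E_{c+1}$ have equal heights, the two signs $V_{(\gamma,c)}$ are equal. If they are $1$, we flip $Z$.

\medskip
{\it Step 3.} We may now assume that every sink is a point $O_c$ with both $V_{(\gamma,c)}=-1$. Fix one. It is a centre, so all mirrors of $E_{c\pm1}$ equal $h(O_c)$. The heights in their orbits are therefore $h(O_c)\pm1$. It follows that $D=1$, that $d(E_{c\pm1})=0$, and that $O_c$ is a leaf of $\eps'$.

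We claim that every leaf $O$ of $\eps$ is a leaf of $\eps'$. Otherwise it is a centre of $\eps'$, and $d(O)=1$. Its two neighbours in column $0$ have their mirrors at $h'(O)$, so their heights for $\eps$ lie between $h(O)$ and $h'(O)$. Thus no arrow leads from $O$ to column $0$. By $(*)$, a walk from $O$ with a step to a smaller column could be shortened until this step is its first. So every walk from $O$ moves to larger columns. It ends at a sink which is either $O$ or has column $\geqslant2$. Both contradict our assumption.

The pairs of spins of $E_{c-1}$ and $E_{c+1}$ are equal in $\eps'$ and opposite in $\eps$. Since $d(E_{c\pm1})=0$, at one of these points both spins of $\eps$ differ from those of $\eps'$. By the claim, this holds along its whole string for $\eps$. So the sites of that string are free.

We apply Lemma \ref{string} to this string. The heights do not change, and both $V_{(\gamma,c)}$ become $1$. Now we flip $O_c$, and $\sum d$ decreases.

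\medskip
{\it Step 4.} Suppose $D=0$. By (\ref{height}), all points have the same spins in $\eps$ and $\eps'$. In particular the strings agree. If the two states of some $E_c$ differ, we are in case (O1), and both unipotent spins differ along the string of $E_c$. Lemma \ref{string} removes these differences one string at a time.
\end{proof}

\subsection{Proof of Theorem \ref{reform}}

The first assertion is Proposition \ref{unitary}. Members of Arthur packets are unitary, so it also gives $\cA\subset\cL$.

The space $\cL$ is graded by infinitesimal character. Let $0\neq y\in\cL\cap\cK_\lambda$. By Proposition \ref{constant}, $f_y$ is a nonzero constant $\kappa$ on some class $\cP$. By Proposition \ref{class}, $\Phi(1_\cP)\in\cA\cap\cK_\lambda$. So
$$y_1=y-\kappa\,\Phi(1_\cP)$$
lies in $\cL\cap\cK_\lambda$, and the support of $f_{y_1}$ is strictly smaller than that of $f_y$. We repeat this. Nonzero functions with strictly decreasing supports are linearly independent, and $\cK_\lambda$ is finite-dimensional. So we reach $0$ after finitely many steps, and $y\in\cA$. \hfill Q.E.D.

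\subsection{An example}

We test the criterion on $G_1={\rm SL}(2,\R)$ at infinitesimal character $1$. The trivial representation $\pi_0$ of $G_0$ has the parameter $m_0=1\otimes S_1$, and $f_{\pi_0}$ is the characteristic function of $\Omega(m_0)$. For $\gamma\in\{1,\sgn\}$ and $X=\gamma\otimes S_1$, (S2) gives
$$\gamma|\cdot|\rtimes\pi_0=u_X^{-1}\,b_X^+\,\pi_0 .$$
Only the order along $X$ can be negative on the support of this element.

If $\gamma=1$, then $X$ is fixed, so $\ord_X\geqslant1$ on $\Omega(m_0)$. Hence the principal series lies in $\cL$. Its constituents are the trivial representation and two discrete series, and all three belong to Arthur packets.

If $\gamma=\sgn$, then $X$ is free, and nothing obstructs it when all spins are $1$. In the notation of 3.3, $b_X^+$ acts on the class of $f_{\pi_0}$ in ${\cal F}^0/{\cal F}^1$ as the injective operator $2T$. So the support of the principal series contains points with $\ord_X=-1$. This principal series is irreducible, and we recover the fact that it is not unitary.

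\end{document}
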